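\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lem}{Lemma}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Example}[Lem]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\begin{center}
{\bf A period criterion for symplectic singularities\\ and the cone at infinity of an affine symplectic variety}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.3cm}

\begin{abstract}
Let $\cX \to C$ be a normal one-parameter degeneration of symplectic varieties whose special fibre $X_0$ is smooth and symplectic in codimension one. No compactness is assumed. We prove that $X_0$ has symplectic singularities if and only if the periods of the symplectic form tend to zero on the $2$-cycles which vanish in codimension two. As an application we characterize the fibres of universal Poisson deformations of conical symplectic varieties: they are exactly the affine Poisson varieties with rational singularities which have a cone at infinity, with bracket of negative degree, that is nondegenerate in codimension one. This answers a problem of Namikawa for equivariantly smoothable cones, and it gives a characterization of the coverings of adjoint orbits.
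\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

Let $X$ be a normal complex variety with a symplectic form $\omega$ on $X^{\reg}$. It is a {\em symplectic variety}, or has {\em symplectic singularities}, if $\omega$ extends to a holomorphic form on a resolution \cite{Be}. It is {\em conical} if, in addition, it is affine, $\C[X]$ is positively graded, and $\omega$ is homogeneous of positive weight. A conical symplectic variety has a universal Poisson deformation
$$\cX^{\rm univ} \longrightarrow H^2(\tilde{X}^{\reg}, \C)/W(X),$$
where $\tilde X$ is a {\bf Q}-factorial terminalization and $W(X)$ is the Weyl group \cite{Na2}, \cite{Na3}. For coverings of nilpotent orbit closures, Namikawa \cite{Na1} constructed this family explicitly and determined $W(X)$. Its fibres are coverings of adjoint orbit closures. Conversely, every such covering occurs as a fibre for a suitable $X$ (\cite{Lo}, \cite{LMM}); the proof uses induction from Levi subalgebras.

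In this article we solve the converse problem without any group action. Let $U = \Spec A$ be an affine Poisson variety of dimension $d$. Suppose that $A$ has a filtration $\C = F_0 \subset F_1 \subset \cdots$ such that $\gr A$ is finitely generated and
$$\{F_i, F_j\} \subset F_{i+j-l} \quad \text{for some } l > 0.$$
The {\em cone at infinity} $K = \Spec (\gr A)$ is then a Poisson scheme. We do not assume that it is reduced, irreducible or normal. Our result is the following (Theorem \ref{cone}).

\begin{quote}
{\em Assume that $U$ has rational singularities and that the bracket of $K$ has rank $d$ outside a subset of codimension $2$. Then $K$ is finitely covered by a conical symplectic variety $X$, and $U$ is a fibre of the universal Poisson deformation of $X$. If $K$ is reduced, then $K = X$.}
\end{quote}

All fibres of universal Poisson deformations satisfy the hypotheses, so this characterizes them. When $U$ is smooth, it follows that $U$ is a deformation of a symplectic resolution; in particular $U$ is simply connected and its odd Betti numbers vanish. When the filtration comes from a finite Poisson map to the dual of an arbitrary Lie algebra, $U$ is a covering of an adjoint orbit closure of a semisimple Lie algebra (Theorem \ref{orbit}). Namikawa asked in \cite{Na4}, Problem (7.1), whether a normal cone with a symplectic form of positive weight on its regular part always has symplectic singularities. We obtain an affirmative answer for every cone with a $\C^*$-equivariant Poisson smoothing (Corollary \ref{problem}). We do not settle the problem for arbitrary cones.

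Good singularities normally pass from a special fibre to the general fibre, and here we have to go in the other direction. This is done by a local criterion, which is our main result (Theorem \ref{criterion}).

\begin{quote}
{\em In a normal one-parameter family of symplectic varieties $(X_t,\omega_t)$, $t \neq 0$, assume that the limit $X_0$ is smooth and symplectic in codimension one. Then $X_0$ is a symplectic variety if and only if
$$\lim_{t \to 0} \int_{\gamma_t} \omega_t = 0$$
for all $2$-cycles $\gamma_t \subset X_t^{\reg}$ which shrink to a general point of a codimension $2$ component of $\Sing X_0$.}
\end{quote}

In the degeneration of $U$ to its cone at infinity, the periods are constant multiples of $t^l$. So the condition is automatic.

For smoothings of isolated hypersurface singularities, the link between rationality and the asymptotics of periods is classical (\cite{Va}; see also \cite{Du}). For compact Calabi--Yau and hyperk\"ahler manifolds, a finiteness condition on the periods yields, after base change, a birational model of the family with canonical special fibre (\cite{To}, \cite{KLSV}, following \cite{Wa}). Those arguments use the Hodge theory of compact fibres and the minimal model program. Theorem \ref{criterion} is local, allows non-isolated singularities, and concerns the given special fibre. Theorem \ref{cone} may be viewed as an algebraic counterpart, in all dimensions, of Kronheimer's classification of ALE spaces \cite{Kr}. The classification of filtered Poisson deformations in \cite{Na3} and \cite{Lo} starts from a cone already known to be a symplectic variety, and we use it in the last step. For adjoint orbits, the irreducibility of the cone at infinity goes back to \cite{BK}.

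In \S 1 we prove an extension theorem for closed $p$-forms and deduce the criterion. We cut the fibres into $p$-dimensional slices, in the spirit of \cite{Gr}. By Stokes' theorem the $L^2$-norms on different slices differ by a bounded amount. On a single slice the norm is controlled by the periods. A theorem of Kebekus and Schnell \cite{KS} then turns the resulting bound into extension. In \S 2 we study the cone at infinity. The examples in \S 3 show that the hypotheses at infinity cannot be dropped.
\vspace{0.3cm}

\begin{center}
\S\ {\bf 1}. Vanishing cycles and symplectic singularities
\end{center}

Let $C$ be a smooth complex algebraic curve, and let $t$ be a local parameter at a point $0 \in C$. We shrink $C$ around $0$ when necessary. Let
$$f: \cX \to C$$
be a flat morphism from a variety, with reduced fibres $X_t$ of dimension $d$. Let $\cX^{\circ}$ be the open set on which $f$ is smooth, so that $\cX^{\circ} \cap X_t = X_t^{\reg}$. We put $Z = \Sing X_0$.

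A {\em vanishing $p$-cycle at} $x \in X_0$ is a continuous family of piecewise smooth $p$-cycles $\gamma_t$ in $X_t^{\reg}$, defined for small real $t > 0$, whose supports converge to $x$ as $t \to 0$. A relative $p$-form $\omega$ on $\cX^{\circ}$ {\em has vanishing periods at} $x$ if $\int_{\gamma_t}\omega_t \to 0$ for every such family.

We use two known results.
\vspace{0.2cm}

(I) (\cite{KS}, Theorem 1.1.) Let $X$ be a reduced complex space of pure dimension $d$, and let $\alpha$ be a closed holomorphic $p$-form on $X^{\reg}$. Then $\alpha$ extends to a resolution of $X$ if and only if the $d$-form $\alpha \wedge \beta$ does so for every locally defined K\"ahler $(d-p)$-form $\beta$. A $d$-form extends if and only if it is locally square integrable on $X$.

(II) (\cite{De}, (3.2.13), (3.2.14).) Let $E$ be a smooth complete variety. A nonzero $p$-form with logarithmic poles along a normal crossing divisor has nonzero cohomology class on every dense Zariski open set on which it is regular. Indeed, it remains logarithmic on a normal crossing compactification of that open set.

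\begin{Thm}\label{extension}
Let $1 \le p \le d$ and assume that $\dim Z \le d-p$. Let $\omega$ be a relative $p$-form on $\cX^{\circ}$ which is closed on each fibre. Assume:

{\rm (i)} for $t \neq 0$, the form $\omega_t$ extends to a resolution of $X_t$;

{\rm (ii)} there is a Zariski closed set $Z' \subset Z$ with $\dim Z' < d-p$ such that $\omega$ has vanishing periods at each point of $Z \setminus Z'$.

Then $\omega_0$ extends to a resolution of $X_0$.
\end{Thm}

{\em Proof}. Fix $x \in Z$. We may assume that $\cX$ is closed in $C \times \C^N$ and that $x = (0,0)$. Write $z$ for the coordinate on $\C^N$, and put $e = d-p$. Take a general linear map
$$g = (g_1, \ldots, g_e): \C^N \to \C^e,$$
and write $dg = dg_1 \wedge \cdots \wedge dg_e$. For general $g$ these forms span $\bigwedge^e (\C^N)^*$. By (I), it is therefore enough to prove that $\omega_0 \wedge dg$ is square integrable near $x$.

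As $g$ is general, $g|_Z$ is finite. By Bertini's theorem, $0$ is a regular value of $g$ on $X_0^{\reg}$. Choose $r > 0$ so that the sphere $|z| = r$ misses the finite set $Z \cap g^{-1}(0)$ and is transverse to $X_0^{\reg} \cap g^{-1}(0)$. For small $\epsilon > 0$, the compact set
$$M = \{(t,z) \in \cX \mid |t| \le \epsilon,\ |g(z)| \le \epsilon,\ |z| = r\}$$
is contained in $\cX^{\circ}$, and the map $(t,g,|z|^2)$ is a submersion along $M$. Let $D \subset \C^e$ be the open ball of radius $\epsilon$.

Take a resolution $\cY \to \cX$ which is an isomorphism over $\cX^{\circ}$. For small $t \neq 0$, the fibre $Y_t$ is a resolution of $X_t$. By (i), $\omega_t$ is a closed holomorphic form on $Y_t$. There is a dense Zariski open set $V \subset C \times \C^e$ over which the map $(t,g): \cY \to C \times \C^e$ is smooth and $\cX^{\circ}$ is dense in each fibre $Y_{t,c}$. For $(t,c) \in V$ with $t \neq 0$ small, we put
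$$N(t,c) = \int_{Y_{t,c} \cap \{|z| \le r\}} i^{p^2}\, \omega_t \wedge \bar{\omega}_t .$$

\begin{Claim}
There is a constant $a$ such that $|N(t,c) - N(t,c')| \le a$ for all small $t \neq 0$ and all $c, c' \in D$ with $(t,c), (t,c') \in V$.
\end{Claim}

{\em Proof}. The points $b \in D$ with $(t,b) \notin V$ form a proper analytic subset. We can join $c$ to $c'$ by a smooth path $\sigma: [0,1] \to D$ of length at most $3\epsilon$ which avoids this subset. Then
$$W = \{(u,y) \in [0,1] \times Y_t \mid g(y) = \sigma(u),\ |z(y)| \le r\}$$
is a compact oriented manifold with corners, of real dimension $2p+1$. Apply Stokes' theorem on $W$ to the closed form $i^{p^2}\omega_t \wedge \bar{\omega}_t$. Up to sign, $N(t,c) - N(t,c')$ is the integral of this form over the face $W \cap \{|z| = r\}$. This face is the pull-back along $\sigma$ of the fibre bundle
$$M \to \{|t| \le \epsilon\} \times \bar{D}.$$
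Since $M$ is compact and $\omega$ is smooth near $M$, the integral is bounded by a fixed multiple of the length of $\sigma$. $\square$

\begin{Claim}
For a general point $c \in D$, the function $N(t,c)$ is bounded as $t \to 0$.
\end{Claim}

{\em Proof}. Choose $c \notin g(Z')$ so that $c$ is a regular value of $g$ on $X_0^{\reg}$ and $C \times \{c\}$ meets $V$. After shrinking $C$, we have $(t,c) \in V$ for all $t \neq 0$. Then $\cS^{\circ} = \cX^{\circ} \cap g^{-1}(c)$ is smooth over $C$, of relative dimension $p$. Let $\cS$ be its closure in $\cX$. The set $P = S_0 \setminus \cS^{\circ}$ is a finite subset of $Z \setminus Z'$.

Blow up $P$, resolve the singularities, and apply semistable reduction \cite{KKMS}. We obtain a base change $C' \to C$ with $t = s^m$, and a proper morphism $h: \cT \to \cS$ with the following properties.

(a) $\cT$ is smooth, it is smooth over $C' \setminus \{0\}$, and $T_0 = \{s = 0\}$ is a reduced simple normal crossing divisor.

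(b) $\cT \to \cS \times_C C'$ is birational, and is an isomorphism over $\cS^{\circ} \times_C C'$.

(c) $h^{-1}(P)$ is a union of components $E_i$ of $T_0$.

\noindent
Each $E_i$ is complete. The other components of $T_0$ are mutually disjoint. In fact, two of them could meet only inside $\bigcup E_i$ by (b), and three components of $T_0$ cannot share a subvariety of codimension $2$ in $\cT$.

For small $s \neq 0$, both $T_s$ and $Y_{t,c}$ are resolutions of $S_t$. Hence $\omega$ is holomorphic on $T_s$. Thus $\omega$ is a rational section of the relative canonical bundle $K_{\cT/C'}$ which is regular outside $\bigcup E_i$. We show that it vanishes along every $E_i$.

Suppose not. Then there is an integer $k \ge 0$ such that $\eta = s^k\omega$ is regular on $\cT$ and is not identically zero on some $E = E_i$. By adjunction, $\eta|_E$ is a nonzero $p$-form with logarithmic poles along $(T_0 - E)|_E$. Remove from $E$ the other components of $T_0$ and the closure of $\cT \setminus (T_0 \cup h^{-1}(\cS^{\circ}))$. A dense open set $E^{\circ}$ remains. By (II), it contains a $p$-cycle $\delta$ with $\int_{\delta}\eta \neq 0$. The function $s$ is a submersion along $E^{\circ}$, so $\delta$ moves in a smooth family of cycles $\delta_s \subset T_s$. For small $s > 0$, the cycle $h(\delta_s)$ lies in $X_t^{\reg}$. These cycles form a vanishing cycle at the point $h(E) \in P$, and
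$$\int_{h(\delta_s)} \omega_t = s^{-k}\left(\int_{\delta}\eta + o(1)\right).$$
The right hand side does not tend to $0$. This contradicts (ii).

Near any point of $T_0$ we can now choose coordinates $w_0, \ldots, w_p$ so that $s = w_0w_1 \cdots w_j$, and so that $w_1, \ldots, w_j$ define components among the $E_i$. The bundle $K_{\cT/C'}$ is generated by
$$\frac{dw_1}{w_1} \wedge \cdots \wedge \frac{dw_j}{w_j} \wedge dw_{j+1} \wedge \cdots \wedge dw_p .$$
Therefore $\omega = u\, dw_1 \wedge \cdots \wedge dw_p$ with $u$ holomorphic. For $s \neq 0$, the map $(w_1, \ldots, w_p)$ is injective on the part of $T_s$ in this chart. So the $L^2$-norm of $\omega$ on the part of $T_s$ in a smaller chart is bounded independently of $s$. Finitely many such charts cover the compact set $T_0 \cap h^{-1}\{|z| \le r\}$. Since $h$ is proper, the claim follows. $\square$
\vspace{0.2cm}

By the two claims, there is a constant $a'$ such that $N(t,c) \le a'$ for all small $t > 0$ and almost all $c \in D$. By Fubini's theorem, the $L^2$-norm of $\omega_t \wedge dg$ on
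$$X_t^{\reg} \cap \{|z| < r,\ |g(z)| < \epsilon\}$$
is bounded independently of $t > 0$. As $f$ is a submersion along $X_0^{\reg}$, the same bound holds for $\omega_0 \wedge dg$ on every compact subset of $X_0^{\reg} \cap \{|z| < r,\ |g(z)| < \epsilon\}$. Hence $\omega_0 \wedge dg$ is square integrable near $x$. $\square$

\begin{Thm}\label{criterion}
Let $f: \cX \to C$ be a flat morphism from a normal variety, and let $\omega$ be a relative symplectic form on the smooth locus $\cX^{\circ}$ of $f$. Assume that $(X_t, \omega_t)$ has symplectic singularities for $t \neq 0$, and that $Z = X_0 \setminus \cX^{\circ}$ has codimension at least $2$ in $X_0$. The following are equivalent.

{\rm (1)} $X_0$ is normal and $(X_0, \omega_0)$ has symplectic singularities.

{\rm (2)} There is a Zariski closed set $Z'$ of codimension at least $3$ in $X_0$ such that $\omega$ has vanishing periods at each point of $Z \setminus Z'$.
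\end{Thm}

{\em Proof}. Put $d = 2n$. The fibre $X_0$ is a generically smooth Cartier divisor in a normal variety, so it is reduced.

Assume (2). By Theorem \ref{extension} with $p = 2$, the form $\omega_0$ extends to a resolution of $X_0$. Hence the normalization $X_0^{\nu}$ has symplectic singularities, and these are canonical. The form $\omega^n \wedge dt$ trivializes $K_{\cX}$. Both $\cX$ and $X_0$ are smooth at the codimension one points of $X_0$, so the different on $X_0^{\nu}$ is zero. By inversion of adjunction (\cite{Ko}, Theorem 4.9), the pair $(\cX, X_0)$ is purely log terminal near $X_0$. The boundary of such a pair is normal (\cite{KM}, Proposition 5.51). Thus $X_0 = X_0^{\nu}$, and (1) holds.

Assume (1). By \cite{Ka1}, Theorem 2.3, $X_0$ has finitely many symplectic leaves. Let $Z'$ be the union of the leaves of codimension at least $4$, and take $x \in Z \setminus Z'$. The relative Poisson bracket defined by $\omega$ extends to the normal variety $\cX$, and it has rank $2n-2$ at $x$. By integrating Hamiltonian vector fields, as in Weinstein's splitting theorem, we get an analytic Poisson isomorphism over $C$:
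$$(\cX, x) \cong (\cS, 0) \times (\C^{2n-2}, 0).$$
Here $\cS \to C$ is a flat deformation of a Du Val singularity. The form on the second factor is exact. So it suffices to treat vanishing cycles in $\cS$.

After a finite base change, $\cS$ has a simultaneous minimal resolution (Brieskorn and Tyurina; see \cite{KM}, Theorem 4.28). The relative $2$-form is holomorphic on it. Let $F$ be the exceptional curve in the special fibre. The family is topologically trivial on a regular neighbourhood of $F$. For small $t$, a vanishing cycle lifts to this neighbourhood and represents a fixed class in $H_2(F, \mathbf{Z})$. Its period converges to the integral of a holomorphic $2$-form over a combination of complex curves, which is zero. $\square$

\begin{Cor}\label{exact}
In the situation of Theorem \ref{criterion}, assume that $\omega_t$ is exact on $X_t^{\reg}$ for $t \neq 0$. Then $X_0$ has symplectic singularities. In particular, suppose that $f$ is affine, that $\cX$ has a $\C^*$-action over $C$ giving a positive grading on each fibre, and that $\omega$ has positive weight. Then $X_0$ is a conical symplectic variety isomorphic to the general fibre.
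\end{Cor}

{\em Proof}. All periods are zero, so Theorem \ref{criterion} applies. In the second statement, $\omega_t$ is exact by Cartan's formula for the Euler vector field. Then $f$ is a family of conical symplectic varieties over a connected curve. The fibres of such a family are isomorphic by \cite{Na5}, \S 3. $\square$
\vspace{0.3cm}

\begin{center}
\S\ {\bf 2}. The cone at infinity
\end{center}

For an affine Poisson scheme with algebra generators $a_i$, the {\em rank} of the bracket at a point $x$ is the rank of the matrix $(\{a_i,a_j\}(x))$. A Poisson scheme of pure dimension $d$ is {\em nondegenerate in codimension one} if the points of rank less than $d$ form a set of dimension at most $d-2$.

\begin{Lem}\label{rank}
Let $X$ be a reduced Poisson scheme of finite type over $\C$, of pure dimension $d$. Every point of rank at least $d$ is a smooth point.
\end{Lem}

{\em Proof}. The radical ideal of $\Sing X$ is stable under all derivations \cite{Se}. So $\Sing X$ is a Poisson subscheme of dimension less than $d$. The rank is less than $d$ on its smooth part, hence on all of $\Sing X$. $\square$
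\vspace{0.2cm}

To include coverings, we allow the filtration to be given on a subalgebra. Let $U = \Spec A$ be an affine Poisson variety of dimension $d > 0$. Let $B \subset A$ be a Poisson subalgebra over which $A$ is a finite module. Assume that $B$ has an exhaustive algebra filtration $\C = F_0 \subset F_1 \subset \cdots$, with $F_i = 0$ for $i < 0$, such that

(a) $\gr B$ is finitely generated, and

(b) $\{F_i, F_j\} \subset F_{i+j-l}$ for a fixed integer $l > 0$.

\noindent
Then $K = \Spec(\gr B)$ has pure dimension $d$ and carries a Poisson bracket of degree $-l$.

\begin{Thm}\label{cone}
Assume that $U$ has rational singularities and that $K$ is nondegenerate in codimension one. Then there is a conical symplectic variety $X$ such that

{\rm (1)} there is a finite surjective Poisson morphism $X \to K$, which is graded after the degrees on $K$ are multiplied by a positive integer;

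{\rm (2)} $U$ is Poisson isomorphic to a fibre of the universal Poisson deformation of $X$.

\noindent
In particular, $K$ is irreducible. If $A = B$ and $K$ is reduced, we can take $X = K$.

Conversely, every fibre of the universal Poisson deformation of a conical symplectic variety satisfies the hypotheses, with $A = B$.
\end{Thm}

{\em Proof}. Consider the Rees algebra
$$\cR = \bigoplus_{i \ge 0} F_i\, t^i \subset B[t].$$
It is a finitely generated domain with $\cR/t\cR = \gr B$ and $\cR[t^{-1}] = B[t^{\pm 1}]$. Put $t = s^m$. Let $\cR'$ and $\cR''$ be the integral closures of $\cR$ in the fraction fields of $B[s]$ and $A[s]$, respectively. Both are finite over $\cR$. By Abhyankar's lemma we can choose $m$ so that $\cR'/s\cR'$ and $\cR''/s\cR''$ are reduced. If $A = B$ and $K$ is reduced, then $\cR$ is already normal, because $\cR[t^{-1}]$ is normal and $\cR/t\cR$ is reduced. In that case we take $m = 1$.

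Put $\cX = \Spec \cR''$ and consider the flat morphism $s: \cX \to \mathbf{A}^1$. Since $A$ is normal, we have
$$\cR'' \subset A[s], \qquad \cR''[s^{-1}] = A[s^{\pm 1}].$$
The ring $\cR''$ is graded by the powers of $s$. Its degree zero part is a domain finite over $\C$, so it equals $\C$. We put $X = \{s = 0\}$. It is a reduced cone of pure dimension $d$, and $X \to K$ is finite and surjective.

Give $A[s^{\pm 1}]$ the $\C[s^{\pm 1}]$-linear bracket $s^{-ml}\{\ ,\ \}$.

\begin{Claim}
This bracket preserves $\cR''$. The morphism $s$ is smooth along $X$ outside a subset of codimension $2$ in $X$, and the bracket defines a relative symplectic form $\omega$ on the smooth locus $\cX^{\circ}$.
\end{Claim}

{\em Proof}. By (b), the bracket preserves $\cR[s]$. It therefore preserves its normalization $\cR'$, by \cite{Ka2}. The map $\cX \to \Spec \cR'$ is \'etale at each generic point of $X$, because $s$ is a uniformizer on both sides. Thus the bracket is regular at these points, as well as on $\cX \setminus X$. By normality it is regular on $\cX$.

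The map $X \to K$ is finite and Poisson. Hence the bracket on $X$ has rank at least $d$ outside a closed set $Z_1$ of codimension at least $2$. By Lemma \ref{rank}, $X \setminus Z_1$ is smooth and symplectic. As $s$ is flat, $X \setminus Z_1 \subset \cX^{\circ}$.

Suppose that the relative bivector degenerates somewhere on $\cX^{\circ}$. Let $H \subset \cX$ be the closure of a component of the zero divisor of its Pfaffian. Then $H$ is stable under $\C^*$, so it contains the vertex. Therefore $H \cap X$ is nonempty and has dimension at least $d-1$. But $H \cap X \subset Z_1$, a contradiction. $\square$
\vspace{0.2cm}

In particular, $U^{\reg}$ carries a symplectic form $\omega_U$. Since $U$ has rational singularities, every holomorphic form on $U^{\reg}$ extends to a resolution (\cite{KS}, \S 1.4). So $U$ is a symplectic variety. Under the identification $\cX \setminus X = U \times \C^*$ we have
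$$\omega_s = s^{ml}\,\omega_U .$$
A vanishing cycle $\gamma_s$ represents a fixed class $\gamma \in H_2(U^{\reg}, \mathbf{Z})$. Since $l > 0$, we get
$$\int_{\gamma_s}\omega_s = s^{ml}\int_{\gamma}\omega_U \longrightarrow 0 .$$
By Theorem \ref{criterion}, $X$ is normal and has symplectic singularities. It is connected, being a cone. Thus $X$ is a conical symplectic variety whose form has weight $ml$. This proves (1).

The algebra $A = \cR''/(s-1)$ now has a filtration with associated graded Poisson algebra $\C[X]$. By Namikawa's theorem (\cite{Na2}, \cite{Na3}; see \cite{Lo}, \S 2.4), the filtered Poisson deformations of a conical symplectic variety are exactly the fibres of its universal Poisson deformation. This proves (2).

Conversely, such a fibre has cone at infinity $X$, which is nondegenerate in codimension one. It has rational singularities, because these are stable under flat deformation \cite{El} and the $\C^*$-action moves each point of the fibre arbitrarily close to the vertex. $\square$

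\begin{Cor}\label{smooth}
In Theorem \ref{cone}, assume that $U$ is smooth. Then $X$ has a projective symplectic resolution $\tilde X$, and $U$ is a fibre of the universal Poisson deformation of $\tilde X$. In particular, $U$ is diffeomorphic to $\tilde X$, it is simply connected, and $H^{\rm odd}(U, \mathbf{Q}) = 0$.
\end{Cor}

{\em Proof}. A conical symplectic variety with a Poisson smoothing has a projective symplectic resolution (\cite{Na2}, \S 5). A fibre of the universal deformation of $\tilde X$ maps to $U$ by a crepant projective birational morphism. This is an isomorphism because $U$ is smooth. The universal deformation of $\tilde X$ is differentiably trivial (cf.\ \cite{Na3}, \S 1). Finally, $\tilde X$ retracts onto its fibre over the vertex. This fibre is simply connected by \cite{Ta}, and it has no odd rational cohomology by \cite{Ka1}, Theorem 2.12. $\square$

\begin{Cor}\label{problem}
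Let $X$ be a normal affine variety with positively graded coordinate ring, and let $\omega$ be a symplectic form of positive weight on $X^{\reg}$. If $\C[X]$ has a filtered Poisson deformation with rational singularities, then $X$ has symplectic singularities. If it has a smooth filtered Poisson deformation, then $X$ has a projective symplectic resolution.
\end{Cor}

{\em Proof}. Apply Theorem \ref{cone} and Corollary \ref{smooth} with $K = X$. $\square$
\vspace{0.2cm}

When the cone is cut out by Casimir functions, the required deformation always exists. So the basic properties of the nilpotent cone hold in the following generality.

\begin{Cor}\label{casimir}
Let $R$ be a finitely generated, positively graded Poisson domain with rational singularities, whose bracket has negative degree. Let $f_1, \ldots, f_r$ be homogeneous Poisson central elements of positive degree. Assume that $\mathcal N = \Spec R/(f_1, \ldots, f_r)$ has codimension $r$ and positive dimension, is generically reduced, and is nondegenerate in codimension one. Then $\mathcal N$ is a conical symplectic variety; in particular it has finitely many symplectic leaves. If $R$ is a polynomial ring, then $\mathcal N$ has a projective symplectic resolution.
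\end{Cor}

{\em Proof}. The ring $R$ is Cohen--Macaulay, so the $f_i$ form a regular sequence. Hence $\mathcal N$ is Cohen--Macaulay and reduced. It is normal by Lemma \ref{rank}, and therefore irreducible. For $c \in \C^r$, the algebra $R/(f_1 - c_1, \ldots, f_r - c_r)$ is a filtered Poisson deformation of $\C[\mathcal N]$. For general $c$ it has rational singularities, and it is smooth if $R$ is a polynomial ring. Now apply Corollary \ref{problem}. $\square$
\vspace{0.2cm}

We return to coverings of orbits. Let $\mathfrak g$ be any finite dimensional complex Lie algebra. For a closed Poisson subvariety of $\mathfrak g^*$, the filtration by polynomial degree satisfies (a) and (b) with $l = 1$. Its cone at infinity $K$ lies in $\mathfrak g^*$, and the rank at $\xi \in K$ is the dimension of the coadjoint orbit of $\xi$.

\begin{Thm}\label{orbit}
For an affine Poisson variety $U$ of positive dimension, the following are equivalent.

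{\rm (1)} $U$ has rational singularities, and there is a finite Poisson morphism $\mu: U \to \mathfrak g^*$, for some Lie algebra $\mathfrak g$, such that the cone at infinity of $\mu(U)$ is nondegenerate in codimension one.

{\rm (2)} $U \cong \Spec \C[\tilde O]$ for a finite covering $\tilde O$ of an adjoint orbit $O$ of a semisimple Lie algebra $\mathfrak s$.
\end{Thm}

{\em Proof}. Assume (1), and apply Theorem \ref{cone} with $B = \C[\mu(U)]$. We obtain a filtration $F'$ of $A = \C[U]$ with $\gr A = \C[X]$, where $X$ is a conical symplectic variety whose form has weight $m$. The linear functions on $\mathfrak g^*$ have degree $m$ on $X$. Hence $\C[X]$ is finite over the subalgebra generated by $\mathfrak s = \C[X]_m$. Under this condition, the main theorem of \cite{Na6} says that $\mathfrak s$ is a semisimple Lie algebra and that $X$ is a finite covering of a nilpotent orbit closure of $\mathfrak s$.

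By Levi's theorem, the surjection of Lie algebras $F'_m \to \mathfrak s$ splits. The splitting gives a Poisson morphism $\nu: U \to \mathfrak s^*$. It is finite because its associated graded map is finite. The Lie algebra $\mathfrak s$ preserves each $F'_i$, so the corresponding simply connected group acts on $U$, and $\nu$ is equivariant. The image of $\nu$ is an irreducible Poisson subvariety which is generically symplectic. It is therefore the closure of an orbit $O$. All orbits in the irreducible variety $\tilde O = \nu^{-1}(O)$ are open, so $\tilde O$ is a single orbit and a finite covering of $O$. Its complement in $U$ has codimension at least $2$. As $U$ is normal, $U = \Spec \C[\tilde O]$.

Assume (2). By the Jordan decomposition, $U$ is a homogeneous fibre bundle whose fibre is the affinization of a covering of a nilpotent orbit of a Levi subalgebra. This fibre is a symplectic variety (cf.\ \cite{LMM}, \S 4.6), so $U$ has rational singularities. The cone at infinity of $\bar O$ lies in the nilpotent cone, and so it is a finite union of orbits of even dimension. Thus (1) holds with $\mathfrak g = \mathfrak s$. $\square$
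\vspace{0.3cm}

\begin{center}
\S\ {\bf 3}. Examples
\end{center}

\begin{Example}
Let $\phi(x,y,z)$ be a weighted homogeneous polynomial of degree $h$ for the weights $(a,b,c)$, with an isolated singularity. Give $X_t = \{\phi = t\}$ the residue form. Its periods are constant multiples of $t^{l/h}$, where $l = a+b+c-h$. For $l > 0$, Theorem \ref{criterion} recovers the classical fact that $X_0$ is a Du Val singularity. For $\phi = x^3+y^3+z^3$ we have $l = 0$. The periods are constant, and $X_0$ is a simple elliptic singularity. So boundedness of the periods does not suffice in Theorem \ref{criterion}, and $l = 0$ cannot be allowed in Theorem \ref{cone}.
\end{Example}

\begin{Example}
Let $U$ be the smooth surface $x^2y = z^2 - 1$, with the nondegenerate bracket
$$\{x,y\} = -2z, \qquad \{y,z\} = 2xy, \qquad \{z,x\} = x^2 .$$
The weights $(1,2,2)$ define a filtration with $l = 1$. The cone at infinity is the Whitney umbrella $x^2y = z^2$. It is reduced, irreducible and generically symplectic, but its bracket vanishes along a line.

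The surface $U$ is not a filtered deformation of any conical symplectic variety. Indeed, projecting to the $x$-axis shows that its Euler number is $2$. So the only candidate is the smooth deformation $xy = z^2-1$ of the $A_1$-singularity, and these two surfaces are not isomorphic \cite{Fi}. Thus nondegeneracy in codimension one cannot be weakened to generic nondegeneracy in Theorem \ref{cone}.
\end{Example}

\begin{Example}
The map $X \to K$ need not be birational onto $K_{\rm red}$, and $\mathfrak s$ may be larger than $\mathfrak g$. Let $U \subset sp(4)$ be the orbit of $\mathrm{diag}(1,0,0,-1)$. Its cone at infinity is supported on $\bar O_{[2^2]}$. The projection $sl(4) \to sp(4)$ identifies a semisimple orbit $SL(4)/GL(3)$ with $U$. It also maps the minimal nilpotent orbit closure of $sl(4)$ two-to-one onto $\bar O_{[2^2]}$. Here $X$ is this double covering, and $\mathfrak s = sl(4)$.
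\end{Example}

\end{document}
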